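# Rational Structures on the Cohomology of Hilbert Modular Forms of Weight One

Claude

*Autonomous unpublished manuscript*

## Indefinite Theta Series and the Motivic Action Conjecture

A Hilbert cusp form of parallel weight one over a field of degree $d$ contributes an exterior algebra on $d$ generators to complex coherent cohomology. Following Prasanna and Venkatesh, Horawa conjectured that this algebra is rational, and that its rational structure is dual to a group of Stark units. Working over $\overline{\mathbb Q}$, we prove the first assertion for every such form, together with its compatibility with quadratic base change. We prove the second one for forms induced from totally real quadratic extensions, for forms whose projective image is the Klein four-group, and for base changes of non-icosahedral forms from $\mathbb Q$ to real multiquadratic fields. The proofs rest on the algebraicity of two kinds of indefinite theta series, viewed as classes in higher coherent cohomology.

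∎ motivic action conjecture
∎ Stark units
∎ indefinite theta series

MSC Primary 11F41
MSC Secondary 11F27, 11F67, 11R42

Prasanna and Venkatesh [PV21] proposed that a system of Hecke eigenvalues occurs in several cohomological degrees because a motivic cohomology group acts on cohomology. Hilbert modular forms of parallel weight one provide a concrete test, since there the motivic group consists of units. Let $F$ be a totally real field of degree $d$, with set of real places $\Sigma$. A newform $f$ of weight one can be conjugated in the variables indexed by any subset $J\subseteq\Sigma$. This yields a Dolbeault class $f\otimes e_J$ on the compactified Hilbert modular variety, and

$$H^i(\overline X,\omega)_f\otimes\mathbb C=f\otimes\textstyle\bigwedge^i\mathbb C^\Sigma .$$

The left hand side is defined over $\overline{\mathbb Q}$, so we obtain a $\overline{\mathbb Q}$-structure $\Lambda^i$ on $\bigwedge^i\mathbb C^\Sigma$. On the other hand, the regulator embeds into $\mathbb C^\Sigma$ the dual $U^\vee$ of the Stark unit group of the adjoint representation of $f$. Horawa's archimedean conjecture [Hor23] predicts that

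$$\Lambda^i=\textstyle\bigwedge^iU^\vee\qquad\text{for }0\le i\le d. \tag{0.1}$$

Horawa showed that the case $i=d$ is equivalent to Stark's conjecture for the adjoint representation. For the intermediate degrees he obtained results on determinants, and numerical evidence for base changes to real quadratic fields. Oh [Oh22], who formulated a conjecture for general Shimura varieties, lists the detection of rational classes in $H^1$ of a Hilbert modular surface among his open problems. The obstacle is that Hecke operators do not separate the classes $f\otimes e_J$ of a given degree. Related results, modulo $p$ over $\mathbb Q$ [HV19; DHRV22; Zha23] and for Siegel modular forms [HP23], concern motivic groups of rank one. We know of no earlier proof of (0.1) for a form with $d\ge2$.

**The exterior algebra.** Our first result, Theorem 3.1, holds for every $f$, whether dihedral or not. It states that

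$$\Lambda^i=\textstyle\bigwedge^i\Lambda^1 .$$

Thus the action by partial complex conjugations comes from a rational exterior algebra, over which the $f$-part of cohomology is free of rank one. In particular, (0.1) is equivalent to its case $i=1$. Theorem 3.2 adds that $\Lambda^1$ behaves under totally real quadratic base change as $U^\vee$ does.

**Stark units.** If $f$ is induced from a quadratic extension $K/F$, then Theorem 4.1 identifies a direct summand of $\Lambda^1$ with the dual of the relative units of $K$. In Theorem 4.3 we deduce (0.1), unconditionally and in all degrees, for the three families named in the abstract. Each of them contains forms with arbitrarily large $d$. If $K$ has exactly one complex place, we show that (0.1) is equivalent to Stark's conjecture.

We work over $\overline{\mathbb Q}$, while Horawa predicts rationality over a specific number field. We do not treat his conjecture modulo $p$. For general $f$, the equality $\Lambda^1=U^\vee$ remains open.

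**Theta series as algebraic classes.** We obtain the product on cohomology from the theta kernel of a quadratic space of signature $(2,2)$. The main point is that this kernel is algebraic in all of its variables. We add positive definite spaces and then divide by their theta series, as Borcherds [Bor98] and Yuan, Zhang, and Zhang [YZZ09] did for modular forms. In higher cohomology such a division requires homotopies. A vanishing theorem shows that they can be chosen rationally.

The units come from binary theta series. We use the error function kernel of Zwegers [Zwe02] in the product form of Westerholt-Raum [Wes15], whose differential is a Kudla–Millson form [KM90]. The idea to realize indefinite theta series in the equivariant cohomology of non-ample line bundles is due to Kallal and Venkatesh, see [Kal26]. We apply it over a Hilbert modular variety, and exploit the components of positive degree along the base.

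# 1 Preliminaries

**§1.1 Hilbert modular varieties.** Throughout, $d\ge2$, and *rational* means defined over $\overline{\mathbb Q}\subset\mathbb C$. We write $a\sim b$ if $a/b\in\overline{\mathbb Q}^\times$. We set $e(x)=\exp(2\pi ix)$, $\tau=x+iy\in\mathbb H^\Sigma$, and $\operatorname{tr}(\xi\tau)=\sum_j\xi_j\tau_j$.

For a neat congruence subgroup $\Gamma\subset\mathrm{SL}_2(F)$, let $X=\Gamma\backslash\mathbb H^\Sigma$. Let $\overline X$ be a smooth projective toroidal compactification, with boundary $\partial X$. The line bundle $\omega$ of parallel weight one is nef and big on $\overline X$. It carries the rational structure for which rational modular forms are those with algebraic Fourier coefficients. Pullback along finite étale covers is injective on coherent cohomology. We may therefore shrink all levels when testing rationality.

By [Har90], a $\bar\partial$-closed form with values in $\omega$ that increases slowly, along with all its derivatives, defines a class in $H^i(\overline X,\omega)$. This class restricts to the Dolbeault class of the form on $X$. Rapidly decreasing forms likewise define classes in $H^i(\overline X,\omega(-\partial X))$. Up to an algebraic factor, Serre duality is the pairing

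$$\int_X\alpha\wedge\beta\wedge d\tau,\qquad d\tau=\textstyle\bigwedge_jd\tau_j. \tag{1.1}$$

The same holds on products of Hilbert modular varieties.

Fix a rational modular form of large weight $k$ that vanishes at no cusp and has smooth divisor $Z\subset X$. Bertini's theorem on the Baily–Borel compactification provides such forms. The variety $Z$ is projective and connected. When we shrink $\Gamma$, we replace $Z$ by its preimage, which has the same properties.

**Lemma 1.1.** *The restriction $H^i(\overline X,\omega)\to H^i(Z,\omega)$ is injective for $i<d$.*

*Proof.* Its kernel is a quotient of $H^i(\overline X,\omega^{1-k})$, which is zero by Kawamata–Viehweg vanishing. ∎

**§1.2 Cohomology of weight one forms.** Let $\Pi$ be the cuspidal representation of $\mathrm{GL}_2(\mathbb A_F)$ attached to a newform of parallel weight one. Its central character is totally odd and of finite order. Let $S(\Pi)$ be its space of vectors of weight one.

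We identify the standard basis of $\mathbb C^\Sigma$ with the forms $e_j=d\bar\tau_j/y_j$, and set $e_J=\bigwedge_{j\in J}e_j$. Let $\varepsilon_J$ be the element with components $\varepsilon=\operatorname{diag}(1,-1)$ at the places in $J$, and set $\varphi^J(g)=\varphi(g\varepsilon_J)$. For $\varphi\in S(\Pi)$ we define

$$\varphi\otimes e_J=\Big(\prod_jy_j\Big)^{-1/2}\varphi^J(g_\tau g_f)\,e_J ,$$

where $g_f$ is a finite adelic matrix and $g_\tau\in\mathrm{SL}_2(\mathbb R)^\Sigma$ is the usual upper triangular matrix that maps $i$ to $\tau$. This is a $\bar\partial$-closed form on the adelic Hilbert modular variety, whose components are finite quotients of varieties $X$.

In the limit over all levels, these forms identify $S(\Pi)\otimes\bigwedge^i\mathbb C^\Sigma$ with the $\Pi$-isotypic part of $H^i$, both for $\omega$ and for $\omega(-\partial X)$ [Har90; Su18; Hor23]. The Hecke action is rational and $S(\Pi)$ is irreducible. Hence the rational classes are

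$$S(\Pi)_{\overline{\mathbb Q}}\otimes\Lambda^i(\Pi)$$

for a unique $\overline{\mathbb Q}$-structure $\Lambda^i=\Lambda^i(\Pi)$ on $\bigwedge^i\mathbb C^\Sigma$. We have $\Lambda^0=\overline{\mathbb Q}$.

Let $\rho$ be the Artin representation of $\Pi$ [RT83], and let $\mathrm{Ad}$ be its trace zero adjoint. We write $L^*(0,\mathrm{Ad})$ for the leading Taylor coefficient at $0$. In any exterior algebra, $[\,\cdot\,]$ denotes the coefficient of the top monomial.

**Proposition 1.2.**

(i) *For a Hecke character $\chi$ of finite order, the substitution $e_j\mapsto\chi_j(-1)e_j$ maps $\Lambda^i(\Pi)$ onto $\Lambda^i(\Pi\otimes\chi)$. In particular, $\Lambda^i(\Pi^\vee)=\Lambda^i(\Pi)$.*

(ii) *An element $x\in\bigwedge^i\mathbb C^\Sigma$ lies in $\Lambda^i$ if and only if $x\wedge\Lambda^{d-i}\subseteq\Lambda^d$.*

(iii) *The line $\Lambda^d$ is spanned by $L^*(0,\mathrm{Ad})^{-1}e_\Sigma$.*

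*Proof.* Multiplication by the locally constant function $\chi\circ\det$ is rational. This gives (i), since $\Pi^\vee$ is a totally odd twist of $\Pi$.

Let $\varphi\in S(\Pi)$ and $\varphi'\in S(\Pi^\vee)$ be the normalized newforms. By translation invariance, the integral of $\varphi^J\varphi'^{\,\Sigma\setminus J}$ is independent of $J$. Therefore (1.1) pairs $\varphi\otimes x$ and $\varphi'\otimes x'$ to $P\,[x\wedge x']$, where $P$ is a non-zero algebraic multiple of the Petersson norm of $\varphi$. Thus $x\in\Lambda^i$ if and only if $P\,[x\wedge\Lambda^{d-i}]\subseteq\overline{\mathbb Q}$. This shows that $\Lambda^d=\overline{\mathbb Q}\,P^{-1}e_\Sigma$, and (ii) follows. Finally, $P\sim L^*(0,\mathrm{Ad})$ by the Rankin–Selberg formula and the functional equation, see [Hor23]. ∎

**§1.3 Stark units.** Set

$$U=U(\Pi)=\operatorname{Hom}_{\operatorname{Gal}(\overline F/F)}\big(\mathrm{Ad},\,\mathcal O_{\overline F}^\times\otimes\overline{\mathbb Q}\big).$$

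For $j\in\Sigma$, choose an embedding $\iota_j:\overline F\to\mathbb C$ above $j$, with complex conjugation $c_j$. The matrix $\rho(c_j)$ has trace zero and spans the line of $c_j$-invariants in $\mathrm{Ad}$. The number

$$\operatorname{reg}_j(u)=\log\big|\iota_j\,u(\rho(c_j))\big|$$

does not depend on $\iota_j$. By Dirichlet's theorem, $\operatorname{reg}:U\otimes\mathbb C\to\mathbb C^\Sigma$ is an isomorphism. Let $U^\vee$ be the set of $x\in\mathbb C^\Sigma$ such that $\sum_jx_j\operatorname{reg}_j(u)\in\overline{\mathbb Q}$ for all $u\in U$.

**Conjecture 1.3** (Horawa, over $\overline{\mathbb Q}$)**.** *We have $\Lambda^i=\bigwedge^iU^\vee$ for all $i$.*

The formulation in [Hor23] involves a choice of algebraic generators of the invariant lines. We have chosen the $\rho(c_j)$. By *Stark's conjecture* we mean its version up to algebraic factors, which for $\mathrm{Ad}$ reads $L^*(0,\mathrm{Ad})\sim\det(\operatorname{reg})$. By Proposition 1.2 (iii), it is the case $i=d$ of Conjecture 1.3.

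**§1.4 Theta functions.** Let $(V,Q)$ be a non-degenerate quadratic space of even dimension over $F$, with bilinear form $(v,w)=Q(v+w)-Q(v)-Q(w)$. We write $\mathcal S(V)$ for the $\overline{\mathbb Q}$-valued Schwartz functions on the finite adeles of $V$.

The Weil representation $r$ is defined on pairs $(g,h)\in\mathrm{GL}_2\times\mathrm{GO}(V)$ for which $\det g$ is the similitude factor of $h$ [HK92]. Its finite part preserves $\mathcal S(V)$. The functions $\theta(g,h;\Phi)=\sum_{v\in V}r(g,h)\Phi(v)$ are left invariant under $F$-points, and they increase slowly along with their derivatives. If $h$ has similitude factor $-1$ at a real place, then

$$r(\varepsilon,h)\Phi(v)=\Phi(h^{-1}v). \tag{1.2}$$

# 2 Theta classes on orthogonal Shimura varieties

In this section, $V$ has signature $(n,2)$ at every real place, where $n\ge2$ is even. Let $D_j$ be one component of the set of lines $\mathbb Cz_j\subset V_j\otimes\mathbb C$ with $(z_j,z_j)=0$ and $(z_j,\bar z_j)<0$. Set $M=\Gamma_V\backslash\prod_jD_j$ for a neat congruence subgroup $\Gamma_V$ of $\mathrm{SO}(V)$ that preserves the $D_j$.

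Let $\mathcal L$ be the line bundle on $M$ whose sections are homogeneous of degree $-1$ in each $z_j$. Both $M$ and $\mathcal L$ are defined over $\overline{\mathbb Q}$. These structures are compatible with embeddings of quadratic spaces, and with the description of the tangent bundle by means of the compact dual [Har85; Mil90].

**§2.1 The theta form.** Set $\tilde z_j=2\bar z_j/|(z_j,\bar z_j)|$ and $R_j(v)=(v,z_j)(v,\tilde z_j)\ge0$. The function

$$b_j(v)=\frac{1-\exp(-2\pi y_jR_j(v))}{(v,z_j)}$$

is smooth in $(\tau_j,z_j)$. With $\bar\partial$ acting on both variables, we have

$$\bar\partial b_j(v)=2\pi\exp(-2\pi y_jR_j(v))\;\bar\partial\big(y_j\,(v,\tilde z_j)\big). \tag{2.1}$$

For $\phi\in\mathcal S(V)$ we define

$$\Theta_V(\phi)=\sum_{v\in V}\phi(v)\,e\big(\operatorname{tr}(Q(v)\tau)\big)\bigwedge_{j\in\Sigma}\bar\partial b_j(v).$$

Each term is $\bar\partial$-closed. The vector $\tilde z_j$ lies in the complexified negative plane of $z_j$, and $\bar\partial\tilde z_j$ is orthogonal to that plane. By (2.1), the coefficients of $\Theta_V(\phi)$ are therefore Siegel theta functions with one linear factor at each place. Their transformation law shows that, for small levels, $\Theta_V(\phi)$ is a $(0,d)$-form on $X\times M$ with values in $\omega^{n/2}\boxtimes\mathcal L$.

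If $W$ is totally positive definite and $\theta(\phi')$ is the holomorphic theta series of $\phi'\in\mathcal S(W)$, then

$$\Theta_{V\oplus W}(\phi\otimes\phi')\big|_{X\times M}=\Theta_V(\phi)\,\theta(\phi'). \tag{2.2}$$

**Theorem 2.1.** *The Dolbeault class of $\Theta_V(\phi)$ on $Z\times M$ comes from the algebraic cohomology group $H^d(Z\times M,\omega^{n/2}\boxtimes\mathcal L)$ over $\overline{\mathbb Q}$.*

We need this for $n=2$, and derive it from two propositions on large $n$. Their proofs follow in §2.2.

**Proposition 2.2.** *Suppose that $n\ge6$ and $i\le d$. Then $H^i(M,\mathcal L)$ is finite dimensional, is the same in the algebraic and the analytic category, and vanishes if $i<d$. For a line bundle $\mathcal N$ on a smooth affine variety $O$ we have, in either category,*

$$H^i(O\times M,\mathcal N\boxtimes\mathcal L)=H^0(O,\mathcal N)\otimes H^i(M,\mathcal L).$$

**Proposition 2.3.** *Suppose that $n\ge6$. The function that assigns to $\tau$ the class of $\Theta_V(\phi)$ in $H^d(M,\mathcal L)$ is a finite sum of products of rational modular forms of weight $n/2$ and rational classes.*

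*Proof of Theorem 2.1.* Let $W=F^4$, with the sum of squares as quadratic form. The theta series of $m\mathcal O_F^4$ tends to $1$ locally uniformly as $m\to\infty$. For large $m$ it therefore has no zero on a given compact subset of $\mathbb H^\Sigma$ that maps onto $Z$. Its $\Gamma$-translates form a finite family $\theta_a=\theta(\phi_a)$, $a\in A$, with $\phi_a\in\mathcal S(W)$. After we shrink $\Gamma$, these are rational sections of $\omega^2$ without a common zero on $Z$.

For non-empty $T\subseteq A$, let $O_T\subseteq Z$ be the affine open set on which no $\theta_a$ with $a\in T$ vanishes. For non-empty $S\subseteq A$, let $M_S$ be the variety attached to $V_S=V\oplus W^S$. We choose all levels, including that of $M$, by intersection with one small congruence subgroup of $\mathrm{SO}(V_A)$. Propositions 2.2 and 2.3 apply to each $M_S$.

Consider the partially ordered set of pairs $\emptyset\ne S\subseteq T\subseteq A$, with an arrow $(S,T)\to(S',T')$ whenever $S\subseteq S'\subseteq T'\subseteq T$. It indexes two diagrams of varieties over $\overline{\mathbb Q}$, and a morphism between them:

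$$Y'_{S,T}=O_T\times M\longrightarrow Y_{S,T}=O_T\times M_S .$$

All of these carry the line bundle $\omega^{n/2}\boxtimes\mathcal L$, which we omit from the notation. Let $H^*(Y)$ be the cohomology of the associated semi-simplicial variety. Its term of degree $p$ is the disjoint union of the $Y_{k_0}$ over all chains $k_0\to\dots\to k_p$. Define $H^*(Y')$ in the same way.

We have $H^*(Y')=H^*(Z\times M)$, algebraically and analytically. As for a Čech complex, it suffices to check for each $x\in Z$ that the pairs with $x\in O_T$ have a contractible nerve. Set $A_x=\{a:\theta_a(x)\ne0\}$. Then the arrows $(S,T)\leftarrow(S,A_x)\to(A_x,A_x)$ provide a contraction.

By Proposition 2.2, no $Y_{S,T}$ has cohomology in degree less than $d$. The spectral sequence of $Y$ thus gives, in both categories,

$$H^d(Y)=\varprojlim H^d(Y_{S,T}). \tag{2.3}$$

By (2.2), the forms

$$\Theta_{S,T}=\Theta_{V_S}\Big(\phi\otimes\bigotimes_{a\in S}\phi_a\Big)\Big/\prod_{a\in S}\theta_a$$

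on $Y_{S,T}$ are compatible with all arrows, and they pull back to $\Theta_V(\phi)$ on $Y'_{S,T}$. They define an analytic class in $H^d(Y)$ whose image in $H^d(Z\times M)$ is the class of $\Theta_V(\phi)$.

By Propositions 2.2 and 2.3, the class of each $\Theta_{S,T}$ comes from a unique algebraic class, and this class is rational. Uniqueness implies that these algebraic classes are compatible. By (2.3), our class in $H^d(Y)$ is algebraic and rational, and so is its image in $H^d(Z\times M)$. ∎

**§2.2 The stable range.** The first step of the next proof is a form of Lan's higher Koecher principle [Lan16]. The other two follow the pattern of Borel's stability argument [Bor74].

*Proof of Proposition 2.2.* Let $M^*\subset\mathbb P^m$ be the Baily–Borel compactification. It has dimension $N=dn$, and its boundary $B$ has dimension at most $d$. Let $p:\overline M\to M^*$ be a smooth projective toroidal compactification, to which we extend $\mathcal L$ canonically. A power of $\mathcal L$ is a pullback from $M^*$. By relative Kawamata–Viehweg vanishing, $\mathcal G=Rp_*(K_{\overline M}\otimes\mathcal L^{-1})$ is therefore a sheaf. Duality yields

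$$Rp_*\mathcal L\cong R\mathcal Hom(\mathcal G,K_{\mathbb P^m})[m-N].$$

Resolving $\mathcal G$, we represent $Rp_*\mathcal L$ by a bounded complex of vector bundles on $\mathbb P^m$ in degrees at least $N-m$. The local cohomology of a vector bundle along $B$ vanishes in degrees less than $m-d$. In the analytic category, this is Scheja's theorem [Sch61].

It follows that $H^i(\overline M,\mathcal L)\to H^i(M,\mathcal L)$ is bijective in both categories for $i<N-d-1$, and in particular for $i\le d$. The same argument applies after taking the product with $O$. By GAGA and the Künneth formula for the projective variety $\overline M$, only the vanishing remains to be shown. We also record that, by finite dimensionality and Serre duality, each linear form on $H^i(M,\mathcal L)$, $i\le d$, is given by integration against a smooth $\bar\partial$-closed form of compact support.

Next we show that a smooth $\mathcal L$-valued $(0,i)$-form on $\overline M$ with $i<d$ is square integrable on $M$, for the invariant metrics. The boundary of $\overline M$ is covered by charts attached to zero-dimensional cusps [AMRT10]. At such a cusp the symmetric domain is a tube $\{w:\operatorname{Im}w\in\prod_jC_j\}$. Here $C_j$ is the positive cone at $j$ of a Lorentzian form $q$ over $F$.

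Write $w=\sum_aw_a\beta_a$ in a basis of the translation lattice such that $\beta_1,\dots,\beta_s$ span the cone of the chart. The coordinates of the chart are the $e(w_a)$. On the chart we have

$$\operatorname{Im}w=w_0+\sum_{a\le s}(u_a-1)\beta_a,\qquad u_a\ge1,$$

where $w_0$ lies in a compact subset of $\prod_jC_j$. Set $h=\prod_jq_j(\operatorname{Im}w_j)$. Up to constants, a local generator of $\mathcal L$ has squared norm $h$, and the invariant volume has density $h^{-n}$. The forms $dw_a$ have norm $O(|\operatorname{Im}w|)$, by homogeneity of the cones.

By symmetry we may consider the region $u_1\ge\dots\ge u_s$, and we set $u_a=1$ for $a>s$. We have to show that $u_1^{2i}h^{1-n}$ is integrable in $u_1,\dots,u_s$. The scalar product of two of $\beta_1,\dots,\beta_s$ is totally positive, unless both lie on one isotropic $F$-line. Such a line contains at most $d$ of them. Expanding $q_j(\operatorname{Im}w_j)$ into non-negative terms, we find that $h\gg(u_1u_{d+1})^d$. Since $\prod_au_a\le u_1^du_{d+1}^{d(n-1)}$, we obtain

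$$u_1^{2i}h^{1-n}\ll u_1^{2i+2d-dn}\prod_au_a^{-1}\le u_1^{-1}\prod_au_a^{-1}.$$

The right hand side is integrable on our region.

Finally, the metric on $M$ is complete. A closed square integrable form is thus the sum of a harmonic one and an $L^2$-limit of exact forms. The latter pairs trivially with closed forms of compact support. So it suffices to show that square integrable harmonic $(0,i)$-forms vanish for $i<d$.

The Laplacian preserves the degree in each $z_j$. Every component $\alpha$ of fixed multidegree of a harmonic form is therefore harmonic, and hence closed. Since $i<d$, there is a place $j$ at which $\alpha$ has degree $0$, so $\alpha$ is holomorphic in $z_j$. If $\alpha\ne0$, its lift to the group generates a unitary lowest weight representation of $\mathrm{SO}(n,2)^0$ of scalar weight $1$. Such representations exist only in weight $0$ and in weights at least $(n-2)/2$ [Wal79]. As $n\ge6$, we have $\alpha=0$. ∎

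*Proof of Proposition 2.3.* Represent a rational linear form on $H^d(M,\mathcal L)$ by a closed form $\beta$ of compact support, and set $g(\tau)=\int_M\Theta_V(\phi)\wedge\beta$. Since $\Theta_V(\phi)$ is closed, $g$ is holomorphic by Stokes's theorem. By Koecher's principle it is a modular form of weight $n/2$. A form of positive weight is determined by its Fourier coefficients of totally positive index $\xi$, so it suffices to show that these are algebraic.

For every $y$, the coefficient of index $\xi$ equals

$$\int_M\sum_{Q(v)=\xi}\phi(v)\bigwedge_j\bar\partial_zb_j(v)\wedge\beta .$$

Let $y=(t,\dots,t)$ and $t\to\infty$. On a compact set we have $\sum_jR_j(v)\ge c|v|^2-\operatorname{tr}\xi$ with $c>0$. By (2.1), the total contribution of the $v$ outside a suitable finite set tends to zero. Moreover, $b_j(v)$ tends to $1/(v,z_j)$ in $L^1_{\mathrm{loc}}(D_j)$. The coefficient is therefore the value at $\beta$ of the current

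$$\sum_{Q(v)=\xi}\phi(v)\bigwedge_j\bar\partial\frac1{(v,z_j)} .$$

This sum runs over finitely many $\Gamma_V$-orbits. The orbit of $v$ contributes a residue current along the special cycle $M_v\to M$ attached to $v^\perp$. The equations $(v,z_j)=0$ identify the determinant of the normal bundle $N_v$ with $\mathcal L^{-1}$. This identification comes from the compact dual, so it is rational. Up to sign, the residue current represents the image of $1$ under the Gysin map

$$H^0(M_v,\mathcal L\otimes\det N_v)\longrightarrow H^d(M,\mathcal L).$$

That image is rational, which completes the proof. ∎

# 3 The exterior algebra and base change

Let $E$ be either $F\times F$ or a totally real quadratic extension of $F$. In the first case we set $\Pi_E=\Pi\boxtimes\Pi$. In the second case $\Pi_E$ is the base change of $\Pi$, which we assume to be cuspidal. Write $j'$ and $j''$ for the two places of $E$ above $j$. We define an injective algebra homomorphism

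$$\Delta:\textstyle\bigwedge\mathbb C^\Sigma\to\bigwedge\mathbb C^{\Sigma_E},\qquad\Delta e_j=e_{j'}+e_{j''}.$$

**Theorem 3.1.** *For every $\Pi$ and every $i$, we have $\Lambda^i(\Pi)=\bigwedge^i\Lambda^1(\Pi)$.*

**Theorem 3.2.** *If $E$ is a field, then $\Delta\Lambda^1(\Pi)=\Lambda^1(\Pi_E)\cap\Delta\mathbb C^\Sigma$.*

Both theorems follow from the next proposition. If $E=F\times F$, the Künneth formula gives $\Lambda^*(\Pi_E)=\Lambda^*(\Pi)\otimes\Lambda^*(\Pi)$, and parts (i) and (ii) of Proposition 1.2 hold for $\Pi_E$.

**Proposition 3.3.** *There is $c\in\mathbb C^\times$ such that $c\,\Delta\Lambda^i(\Pi)\subseteq\Lambda^i(\Pi_E)$ for $1\le i<d$, and also for $i=d$ if $E$ is a field.*

*Proof of Theorem 3.1.* Take $E=F\times F$. The case $i=1$ of Proposition 3.3 shows that $c$ is algebraic. Let $2\le i<d$, and suppose that the theorem holds in degree $i-1$. The component of $\Delta$ of bidegree $(1,i-1)$ maps $\Lambda^i$ into $\Lambda^1\otimes\bigwedge^{i-1}\Lambda^1$. This component is injective, and it is rational for the structures induced by $\Lambda^1$. Hence $\Lambda^i\subseteq\bigwedge^i\Lambda^1$, and equality follows by comparing dimensions. For $i=d$, we use the inclusion $\Lambda^1\wedge\Lambda^{d-1}\subseteq\Lambda^d$ from Proposition 1.2. ∎

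*Proof of Theorem 3.2.* Choose linearly independent $x,x'\in\Lambda^1(\Pi)$. Proposition 3.3 for $i=2$ shows that $c\,\Delta(x\wedge x')$ is rational. The case $i=1$, combined with Theorem 3.1 for $\Pi_E$, shows that $c^2\Delta(x\wedge x')$ is rational. Thus $c$ is algebraic, and we conclude by comparing dimensions. ∎

*Proof of Proposition 3.3.* Let $\sigma$ be the involution of $E/F$. We take

$$V=\{v\in\mathrm{Mat}_2(E):v^{\mathrm t}=v^\sigma\},\qquad Q=\det .$$

An element $h\in\mathrm{GL}_2(E)$ acts by $v\mapsto hv(h^\sigma)^{\mathrm t}$, with similitude factor $N_{E/F}\det h$. We have $V_j=\mathrm{Mat}_2(\mathbb R)$. Set $p(\tau)=(\tau,1)^{\mathrm t}$, and parametrize $D_j$ by $z_j=p'p''^{\,\mathrm t}$, where $p'=p(\tau_{j'})$ and $p''=p(\tau_{j''})$.

We obtain a rational morphism $X_E\to M$ and an isomorphism, algebraic over $\mathbb C$, between the pullback of $\mathcal L$ and $\omega$. Since $X_E$ has only constant regular functions, this isomorphism is rational up to a scalar. The scalar does not change when we shrink the level. Write $\Theta(\phi)$ for the pullback of $\Theta_V(\phi)$ to $X\times X_E$, normalized by this scalar.

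The form $\Theta(\phi)$ defines a class on $\overline X\times\overline X_E$. By Theorem 2.1, its restriction to $Z\times Z_E$ is rational, where $Z_E=Z\times Z$ if $E$ is split. By Lemma 1.1, its Künneth component of bidegree $(d-i,i)$ is rational for all $i$ in the statement.

We now determine the shape of $\Theta(\phi)$. From $\bar\partial y=\frac i2d\bar\tau$ and $\bar\partial(\bar p/y)=-\frac i2\,p\,d\bar\tau/y^2$ we find that

$$\bar\partial(y_j\tilde z_j)=\frac{i\,y_j}{4y_{j'}y_{j''}}\Big(\bar p'\bar p''^{\,\mathrm t}\,e_j-p'\bar p''^{\,\mathrm t}\,e_{j'}-\bar p'p''^{\,\mathrm t}\,e_{j''}\Big).$$

Let $\Phi_j$ be the product of $(v,\bar z_j)$ and the Gaussian, both taken at the base point $\tau_j=\tau_{j'}=\tau_{j''}=i$. We have $\varepsilon\,\bar p(i)=-p(i)$. By (1.2) and (2.1), $\Theta(\phi)$ is a constant multiple of the theta series of the form-valued Schwartz function

$$\phi\otimes\bigwedge_j\Big(\Phi_j\,e_j-r(\varepsilon_j,\varepsilon_{j'})\Phi_j\,e_{j'}-r(\varepsilon_j,\varepsilon_{j''})\Phi_j\,e_{j''}\Big). \tag{3.1}$$

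Let $G$ be the group of pairs $(g,h)$ with $\det g=N_{E/F}\det h$. At a small level, its adelic locally symmetric space is a finite union of finite quotients of varieties $X\times X_E$. On the component indexed by $(g_f,h_f)$ we place the form $\Theta(r(g_f,h_f)\phi)$, and we call the resulting form $\Theta$. Fix rational vectors $\varphi\in S(\Pi)$ and $\varphi'\in S(\Pi_E^\vee)$, and integrate over all components:

$$T(x,x')=\int\Theta\wedge(\varphi\otimes x)\wedge(\varphi'\otimes x')\wedge d\tau\wedge d\tau_E .$$

By Serre duality, $T(x,x')$ is algebraic for $x\in\Lambda^i(\Pi)$ and $x'\in\Lambda^{2d-i}(\Pi_E)$.

Set $\Phi=\bigotimes_j\Phi_j$. The term of (3.1) with monomial $e_\Sigma$ contributes to $T$ through the integral

$$P=\int\theta(g,h;\phi\otimes\Phi)\,\varphi(g)\,\varphi'^{\,\Sigma_E}(h)\,d(g,h).$$

If we replace $e_j$ by $e_{j'}$ in a monomial, then the complementary monomial gains $e_j$ and loses $e_{j'}$. All three factors of the integrand are then translated by the same element $(\varepsilon_j,\varepsilon_{j'})$ of $G$, so the integral is unchanged. The same holds for $j''$. Hence there is a constant $c_1\ne0$ such that

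$$T(x,x')=c_1P\,[\kappa\wedge x\wedge x'],\qquad\kappa=\bigwedge_j(e_j-\Delta e_j).$$

Since $\kappa\wedge(e_j-\Delta e_j)=0$, and since $\Delta x\wedge x'$ has degree $2d$, we have

$$\kappa\wedge x\wedge x'=\kappa\wedge\Delta x\wedge x'=e_\Sigma\wedge\Delta x\wedge x'.$$

The proposition now follows from Proposition 1.2 (ii), provided that $P\ne0$ for some $\phi$, $\varphi$, and $\varphi'$.

By linearity, we may allow complex data for this last step. The global theta lift of $\Pi$ to $\mathrm{GL}_2(\mathbb A_E)$ is non-zero and equals $\Pi_E$. For split $E$ this is Shimizu's theorem [Shi72], and otherwise it is the Doi–Naganuma lift [Kud78; Cog85]. We check that our archimedean vectors detect it.

The restriction of $\Pi_j$ to $\mathrm{SL}_2(\mathbb R)$ is the sum of two limits of discrete series, which $\varepsilon$ interchanges. Translating by elements $(\varepsilon_j,\varepsilon_{j'})$, we see that the lift is non-zero on the product of the holomorphic ones. Their $K$-type of minimal degree has weight $1$. By Howe's theory [How89, §§3–4], the lift remains non-zero on this $K$-type and on the corresponding joint harmonics. These harmonics are the Gaussian times the linear forms on the negative plane. They are spanned by the $\mathrm O(2)\times\mathrm O(2)$-translates of $\Phi_j$.

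So the lift of some $\varphi\in S(\Pi)$ with respect to some $\phi\otimes\Phi$ is a non-zero function on $\mathrm O(V)(\mathbb A_F)$. By real approximation, it is non-zero at a point whose infinite part lies in the identity component, which is the image of $\mathrm{SL}_2(E\otimes\mathbb R)$. Absorbing the finite part into $\phi$, we obtain a non-zero vector in $S(\Pi_E)$. If $\varphi'^{\,\Sigma_E}$ is its complex conjugate, then $P\ne0$. ∎

# 4 Indefinite theta series and Stark units

**§4.1 Dihedral forms.** Suppose that $\rho$ is induced from a character $\psi$ of a quadratic extension $K/F$, with quadratic character $\eta$. Let $\psi'$ be the conjugate of $\psi$. The decomposition $\mathrm{Ad}=\eta\oplus\operatorname{Ind}(\psi/\psi')$ yields $U=U_\eta\oplus U'$.

Let $I\subseteq\Sigma$ be the set of places that split in $K$, and set $m=\#I$. In the standard basis of the induced representation, $\rho(c_j)$ is diagonal for $j\in I$ and antidiagonal otherwise. Hence $U_\eta^\vee$ is a $\overline{\mathbb Q}$-structure on $\mathbb C^I$, and $U'^\vee$ is one on $\mathbb C^{\Sigma\setminus I}$.

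**Theorem 4.1.** *We have $\Lambda^1=U_\eta^\vee\oplus(\Lambda^1\cap\mathbb C^{\Sigma\setminus I})$.*

We use the quadratic space $K$ with its norm form $Q$. For $j\in I$, choose a place $w_j$ above $j$. Write $v_1$ and $v_2$ for the coordinates of $K_j$ at $w_j$ and at its conjugate. For $t\in\mathbb R^I$, set

$$\ell_j(v)=e^{t_j}v_2-e^{-t_j}v_1,\qquad\mathcal E(x)=\int_0^xe^{-\pi u^2}\,du,\qquad\delta=\bar\partial+d_t .$$

Let $\Gamma_K$ be a small subgroup of finite index in the units of relative norm one. It has rank $m$, and it acts on $\mathbb R^I$ by $t_j\mapsto t_j+\log|u|_{w_j}$. The quotient is a compact torus $\mathbb T$. For $\phi\in\mathcal S(K)$, the series

$$\Theta_K(\phi)=\sum_{v\in K}\phi(v)\,e\big(\operatorname{tr}(Q(v)\tau)\big)\bigwedge_{j\in I}\delta\,\mathcal E\big(\sqrt{y_j}\,\ell_j(v)\big)$$

is, at small levels, a $\delta$-closed form on $X\times\mathbb T$ with values in $\omega$.

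**Proposition 4.2.** *There is $c\in\mathbb C^\times$ such that $c\int_\gamma\Theta_K(\phi)$ defines a rational class in $H^{m-i}(Z,\omega)$ for all $\phi\in\mathcal S(K)$, all $i$, and all $\gamma\in H_i(\mathbb T,\mathbb Z)$.*

*Proof.* Let $L=\mathcal O_K$, and let $L^\vee$ be its dual for $\operatorname{tr}(\cdot,\cdot)$. The tori $(K\otimes_{\mathbb Q}\mathbb C)/(\tau L+L^\vee)$ form an abelian scheme $p:B\to Z$. It is isogenous to the square of the universal abelian scheme, and is thus defined over $\overline{\mathbb Q}$. Let $\mathcal J$ be the line bundle on $B$ with the factors of automorphy of a Jacobi form of index $Q$. These are

$$e\big(-\operatorname{tr}(Q(\lambda)\tau+(\lambda,z))\big)\qquad\text{and}\qquad e\Big(\operatorname{tr}\frac{cQ(z)}{c\tau+d}\Big)$$

for the translation by $\tau\lambda+\mu$ and for $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$, respectively.

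By GAGA, $\mathcal J$ is algebraic. It is symmetric, and it is rigidified along the zero section. Such line bundles form an unramified group scheme over $Z$, because $1-[-1]^*$ acts by $2$ on the Lie algebra of the Picard scheme. Hence $\mathcal J$ is rational. The group $\Gamma_K$ acts on $B$ and on $\mathcal J$. This action preserves the rigidification, so it is rational, too.

Set $a=\operatorname{Im}(z)/y$, let $\bar\partial$ act on $z$ as well, and consider

$$\Xi=\sum_{v\in L}e\big(\operatorname{tr}(Q(v)\tau+(v,z))\big)\bigwedge_{j\in I}\delta\,\mathcal E\big(\sqrt{y_j}\,\ell_j(v+a)\big).$$

Its coefficients with respect to $dt_j$, $e_j$, and $\ell_j(\bar\partial a)$ are Siegel theta functions with characteristics. By their transformation law, $\Xi$ is a form on $\mathbb R^I\times B$ with values in $\mathcal J\otimes\omega$, if $\Gamma$ is small. It is $\delta$-closed and $\Gamma_K$-invariant. It thus defines a class in the equivariant cohomology $H^m_{\Gamma_K}(B,\mathcal J\otimes\omega)$.

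On each fiber of $p$, the bundle $\mathcal J$ has index $m$ and Pfaffian $1$. So $R^ip_*\mathcal J$ vanishes for $i\ne m$ and is a line bundle for $i=m$. Therefore

$$H^m_{\Gamma_K}(B,\mathcal J\otimes\omega)=H^0(Z,R^mp_*\mathcal J\otimes\omega)^{\Gamma_K}. \tag{4.1}$$

We claim that the section defined by $\Xi$ has no zero. For fixed $\tau$ and $t$, the form $\Xi$ is a non-zero multiple of $g\bigwedge_j\ell_j(d\bar z)$, where

$$g=\sum_{v\in L}e\big(\operatorname{tr}(Q(v)\tau+(v,z))\big)\exp\Big(-\pi\sum_{j\in I}y_j\ell_j(v+a)^2\Big).$$

This is a non-zero Fourier series. The point $t$ decomposes $K\otimes\mathbb R$ into a positive part, the common kernel of the $\ell_j$, and a negative part. Each term of $g'=\bar g\exp(-4\pi\operatorname{tr}(yQ(a)))$ is a holomorphic function times a function of the positive part of $v+a$. The product of $g'$ with the $2d-m$ antiholomorphic differentials of the positive part is therefore closed. It has values in $\mathcal J^{-1}$, and its pairing with $\Xi$ is a non-zero multiple of $\int gg'>0$. This proves the claim.

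Since $Z$ is projective and connected, the space (4.1) has dimension one. Hence the class of $c\,\Xi$ is rational for some $c\in\mathbb C^\times$.

Now let $\alpha,\beta\in K$. After we shrink $\Gamma$ and $\Gamma_K$, the equation $z=\tau\alpha+\beta$ defines a rational, invariant torsion section $s$ of $B$. We have

$$e\big(\operatorname{tr}(Q(\alpha)\tau+(\alpha,\beta))\big)\,s^*\Xi=\Theta_K(\phi_{\alpha,\beta}),\qquad\phi_{\alpha,\beta}(v)=e(\operatorname{tr}(v,\beta))\,\mathbf 1_{\alpha+L}(v).$$

The exponential factor on the left trivializes $s^*\mathcal J$. This trivialization is rational. Indeed, if $ks=0$, then its $k^2$-th power agrees up to a root of unity with the one induced by the rigidified isomorphism $[k]^*\mathcal J\cong\mathcal J^{k^2}$. Thus $c\,\Theta_K(\phi_{\alpha,\beta})$ is a rational element of

$$H^m_{\Gamma_K}(Z,\omega)=\bigoplus_iH^i(\mathbb T,\overline{\mathbb Q})\otimes H^{m-i}(Z,\omega).$$

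The functions $\phi_{\alpha,\beta}$ span $\mathcal S(K)$, and the proposition follows. ∎

*Proof of Theorem 4.1.* Since $\Pi\otimes\eta=\Pi$, Proposition 1.2 (i) shows that $\Lambda^1$ is the sum of its intersections with $\mathbb C^I$ and $\mathbb C^{\Sigma\setminus I}$. It remains to prove that $U_\eta^\vee\subseteq\Lambda^1$.

For $j\in I$, let $h_j=(-1,1)\in K_j^\times$ and $s_j=\psi(h_j)=\pm1$. If $\iota_j$ extends $w_j$, then $\rho(c_j)=s_j\operatorname{diag}(1,-1)$. Evaluation at $\operatorname{diag}(1,-1)$ therefore identifies $U_\eta$ with $\Gamma_K\otimes\overline{\mathbb Q}$ in such a way that $\operatorname{reg}_j(u)=s_j\log|u|_{w_j}$. Consequently, $U_\eta^\vee$ is spanned by the vectors

$$\lambda^\sharp=\sum_{j\in I}s_j\lambda_je_j,\qquad\text{where}\quad\lambda=\sum_{j\in I}\lambda_j\,dt_j\in H^1(\mathbb T,\mathbb Z).$$

We have

$$\delta\,\mathcal E(\sqrt{y_j}\,\ell_j)=\sqrt{y_j}\,e^{-\pi y_j\ell_j^2}\Big(\frac{\partial\ell_j}{\partial t_j}\,dt_j+\frac i4\,\ell_j\,e_j\Big).$$

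Set $\Phi_j=(v_1+v_2)e^{-\pi(v_1^2+v_2^2)}$ for $j\in I$. Let $\Phi_j$ be the Gaussian for $j\notin I$, and set $\Phi=\bigotimes_j\Phi_j$. By (1.2), the Schwartz function of $\Theta_K(\phi)$ at $j\in I$ is

$$\Phi_j\,dt_j+\tfrac i4\,r(\varepsilon_j,h_j)\Phi_j\,e_j .$$

We argue as for Proposition 3.3, now with the group of pairs $(g,h)\in\mathrm{GL}_2\times K^\times$ that satisfy $\det g=Q(h)$. The components of its locally symmetric space are finite quotients of spaces $X\times\mathbb T$. The character $\psi$ is constant and algebraic on each of them. For rational $\varphi\in S(\Pi^\vee)$, set

$$P=\int\theta(g,h;\phi\otimes\Phi)\,\varphi^\Sigma(g)\,\psi(h)\,d(g,h).$$

The integral of $\theta\psi$ over the norm one torus is Hecke's theta series, which lies in $S(\Pi)$ [JL70, §12]. Its Fourier coefficients are products of local integrals. Those at infinity are non-zero, since $\psi$ is the sign character on the norm one torus at $j\in I$ and is trivial at $j\notin I$. We can thus choose $\phi$ and $\varphi$ such that $P\ne0$.

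Translation by $(\varepsilon_j,h_j)$ multiplies $\psi$ by $s_j$. For a constant form $\lambda$ on $\mathbb T$ we hence obtain

$$\int\psi\,\Theta_K\wedge\lambda\wedge(\varphi\otimes x)\wedge d\tau=c_1P\,[\kappa\wedge\lambda\wedge x],\qquad\kappa=\bigwedge_{j\in I}\Big(dt_j+\frac i4s_je_j\Big),$$

with a constant $c_1\ne0$. By Proposition 4.2 and Lemma 1.1 in degrees $0$ and $1$, the left hand side lies in $c^{-1}\overline{\mathbb Q}$ in the following two cases.

First, let $\lambda=1$ and $x\in\Lambda^d$. We find that $x\mapsto cc_1P\,[\kappa\wedge x]$ is a non-zero rational linear form on $\bigwedge^d\mathbb C^\Sigma$. Second, let $\lambda\in H^1(\mathbb T,\mathbb Z)$ and $x\in\Lambda^{d-1}$. Since $\kappa\wedge\lambda=-\frac i4\,\kappa\wedge\lambda^\sharp$, we find that $\lambda^\sharp\wedge\Lambda^{d-1}\subseteq\Lambda^d$. Proposition 1.2 (ii) yields $\lambda^\sharp\in\Lambda^1$. ∎

**§4.2 Cases of Horawa's conjecture.** Stark's conjecture is known for representations with rational character, and for abelian characters of $\mathbb Q$ and of imaginary quadratic fields. It is compatible with direct sums and with induction [Sta80; Tat84].

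**Theorem 4.3.** *Conjecture 1.3 holds in each of the following cases.*

(i) *The representation $\rho$ is induced from a totally real quadratic extension of $F$.*

(ii) *The projective image of $\rho$ is the Klein four-group.*

(iii) *The representation $\rho$ is induced from a quadratic extension with exactly one complex place, and Stark's conjecture holds for $\mathrm{Ad}$. The latter is true if the projective image has order $6$, $8$, or $12$.*

(iv) *The field $F$ is a compositum of real quadratic fields, and $\Pi$ is the base change of a weight one form $\Pi_0$ over $\mathbb Q$ that is not icosahedral.*

*Proof.* By Theorem 3.1, it suffices to show that $\Lambda^1=U^\vee$. In case (i) we have $I=\Sigma$, so this is Theorem 4.1. In case (ii), $\mathrm{Ad}$ is the sum of three quadratic characters, and we apply Theorem 4.1 to each of them.

In case (iii), Theorem 4.1 shows that $\Lambda^1=U_\eta^\vee\oplus aU'^\vee$ for some $a\in\mathbb C^\times$. Theorem 3.1 then gives $\Lambda^d=a\bigwedge^dU^\vee$. By Proposition 1.2 (iii), Stark's conjecture is equivalent to $a\sim1$. For the three given orders, $\mathrm{Ad}$ has rational character.

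Before we treat (iv), we observe that the conjecture for a quadratic base change $\Pi_E$ implies the one for $\Pi$. Indeed, the norm $U(\Pi_E)\to U(\Pi)$ is surjective, and the $j$-th regulator of the norm of $u$ is $\operatorname{reg}_{j'}(u)+\operatorname{reg}_{j''}(u)$. Thus $\Delta U(\Pi)^\vee=U(\Pi_E)^\vee\cap\Delta\mathbb C^\Sigma$, and Theorem 3.2 applies. Adjoining the square root of a large prime preserves cuspidality, so we may assume that $d\ge4$.

The group $\operatorname{Gal}(F/\mathbb Q)$ acts rationally on the adelic Hilbert modular variety. It preserves $\Pi$ and permutes the $e_j$, so it preserves $\Lambda^1$. Identify it with $\Sigma$, and set $f_\chi=\sum_j\chi(j)e_j$ for each of its characters $\chi$. Then

$$\Lambda^1=\bigoplus_\chi\overline{\mathbb Q}\,a_\chi^{-1}f_\chi,\qquad U^\vee=\bigoplus_\chi\overline{\mathbb Q}\,r_\chi^{-1}f_\chi ,$$

where $a_\chi\in\mathbb C^\times$, and $r_\chi$ is the rank one Stark regulator of $\mathrm{Ad}(\Pi_0)\otimes\chi$.

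Set $b_\chi=a_\chi/L^*(0,\mathrm{Ad}(\Pi_0)\otimes\chi)$. Theorem 3.1 and Proposition 1.2 (iii) imply that $\prod_\chi b_\chi\sim1$. For $\chi\ne1$, the same argument applies over the quadratic field of $\chi$. By repeated use of Theorem 3.2, the two numbers that occur there are $a_1$ and $a_\chi$, up to algebraic factors. Hence $b_1b_\chi\sim1$. We infer that $b_1^{d-2}\sim1$, and then that $b_\chi\sim1$ for all $\chi$.

It remains to apply Stark's conjecture to $\mathrm{Ad}(\Pi_0)\otimes\chi$. If $\Pi_0$ is tetrahedral or octahedral, this representation has rational character. If $\Pi_0$ is induced from an imaginary quadratic field, it is the sum of a Dirichlet character and the induction of a character of that field. If $\Pi_0$ is induced from a real quadratic field, case (i) applies. ∎

*Remark 4.4.* For icosahedral $\Pi_0$, the proof shows that Conjecture 1.3 over a multiquadratic field is equivalent to Stark's conjecture for the twists $\mathrm{Ad}(\Pi_0)\otimes\chi$.

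*Example 4.5.* Let $F$ be real quadratic with character $\chi$, and let the cusp form $f$ be the base change of a non-icosahedral newform of weight one. Then

$$\frac{f\otimes(e_1+e_2)}{r_1}\qquad\text{and}\qquad\frac{f\otimes(e_1-e_2)}{r_\chi}$$

form a basis of $H^1(\overline X,\omega)_f$ over $\overline{\mathbb Q}$. These are the classes that Horawa investigated numerically in [Hor23].
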